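\documentclass[10pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\sS}{\mathscr S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\,\mathrm d}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[A non-asymptotic Crisanti--Sommers formula]{A non-asymptotic Crisanti--Sommers formula for non-convex multi-species spherical spin glasses}
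\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the free energy of a finite multi-species spherical spin glass, convex or not, with the Crisanti--Sommers formula. The formula is an upper bound at every size. If each species has at least $n$ coordinates, it is also a lower bound up to a normalized error of order $(\log n/n)^{2/3}$. The constant is absolute: it does not depend on the number of species, their proportions, the covariance function, or the temperature. The exponent $2/3$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}

How far can the free energy of a finite multi-species spherical spin glass be from the variational formula for its limit? We answer this question up to a logarithmic factor, for all models at once. Let $\sS$ be a finite set of species, with sizes $n_s\ge1$, and set $N:=\sum_sn_s$ and $n:=\min_sn_s$. A configuration $\sigma=(\sigma_s)_{s\in\sS}$ consists of one \emph{unit} vector $\sigma_s\in\R^{n_s}$ per species. We write $P$ for the uniform probability measure on configurations, and $R:=(\sigma^1_s\cdot\sigma^2_s)_{s\in\sS}$ for the overlap. Let
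\[
\xi(r)=\sum_{k\in\mathbb Z_+^{\sS}}c_kr^k,\qquad r^k:=\prod_sr_s^{k_s},\qquad c_k\ge0,\qquad\xi(\one)<\infty,
\]
and let $H$ be the centered Gaussian field with $\E H(\sigma^1)H(\sigma^2)=\xi(R)$. The temperature and the usual factor $N$ are absorbed in $\xi$. The free energy is
\[
F(\xi,0):=\E\log\int e^{H(\sigma)}P(\mathrm d\sigma).
\]
Let $\cQ$ be the set of bounded, nondecreasing, left-continuous paths from $(0,1]$ to $\R_+$. For $q\in\cQ^\sS$, the enriched free energy $F(\xi,q)$ includes a cascade field with covariance $q_s$ acting on species~$s$; it is defined in Subsection~\ref{s.cascade}. For $p\in\cQ$ with $p(1)<1$, set
\[
\chi_p(z):=\int_0^1(1-p(u))\wedge z\d u,\qquad S(p):=\frac12\int_0^1\Big(\frac1{\chi_p(z)}-\frac1z\Big)\d z\ge0.
\]
In terms of quantile functions, the Crisanti--Sommers formula \cite{CS} reads
\begin{equation}\label{e.P}
\cP(\xi,q):=\inf_p\Big\{\frac12\int_0^1\big(\xi(\one)-\xi(p)+q\cdot(\one-p)\big)\d u+\sum_sn_sS(p_s)\Big\},
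\end{equation}
where $p$ ranges over the elements of $\cQ^\sS$ with $p_s(1)<1$ for all $s$. Put $\eps_n:=(n^{-1}\log 2n)^{2/3}$.

\begin{theorem}\label{t.main}
There is an absolute constant $C$ such that, for all $\sS$, $(n_s)$, $\xi$ and $q$,
\begin{equation}\label{e.main}
0\le\cP(\xi,q)-F(\xi,q)\le C\eps_n\Big(\cP(\xi,q)+N+\sum_sq_s(1)\Big).
\end{equation}
This becomes false if $\eps_n$ is replaced by any $o(n^{-2/3})$.
\end{theorem}

We do not know whether the logarithm in $\eps_n$ can be removed. For $h\in\R^N$, let $F(\xi,q,h)$ be the free energy with $h\cdot\sigma$ added to the Hamiltonian.

\begin{corollary}\label{c.main}
The following statements hold with an absolute constant $C$.
\begin{enumerate}
\item If $n\ge2$ and $\xi_h(r):=\xi(r)+\sum_s|h_s|^2r_s/n_s$, then
\[
|F(\xi,q,h)-\cP(\xi_h,q)|\le C\eps_n\Big(\cP(\xi_h,q)+N+\sum_sq_s(1)\Big).
\]
\item If $\xi$ is a polynomial and $\mathcal G:=\limsup_{\beta\to\infty}\beta^{-1}\cP(\beta^2\xi,0)$, then
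\[
(1-C\eps_n)\,\mathcal G\le\E\max H\le\mathcal G.
\]
\item If $\partial_s\xi(\one)\le Bn_s$ for all $s$, and $\bar n:=N/|\sS|$, then
\[
0\le\cP(\xi,0)-F(\xi,0)\le C(1+B)N(\bar n^{-1}\log2\bar n)^{2/5}.
\]
\end{enumerate}
\end{corollary}

The limit free energy was identified in \cite{WKC,Tal} for one species, and in \cite{BS} for convex multi-species models. The closest work is that of Chen and Mourrat \cite[Theorem~1.1]{CM}, who removed the convexity assumption; see \cite{Chen} for an extension to vector spins. Their theorem concerns a fixed set of species with positive limiting proportions and a fixed entire covariance function, and it gives no rate. Their model corresponds to taking $2tN\xi((\lambda_{N,s}r_s)_s)$, $2n_sq^s$ and $n_s|h^s|$ for our $\xi(r)$, $q_s$ and $|h_s|$. Their free energy is then
\[
\bar F_N(t,q)=-F/N+t\xi(\lambda_N)+\lambda_N\cdot\int_0^1q,
\]
and their Hopf formula agrees with \eqref{e.P} under this correspondence, by \cite[Theorem~2.3]{CIM}. Part (1) of the corollary thus shows that, for bounded $q$, the quantity $\bar F_N(t,q)$ is within $O((\log N/N)^{2/3})$ of the Hopf formula with proportions $\lambda_N$. Part (3) allows any number $o(N)$ of species. For $\xi(r)=\prod_sr_s$, part (2) determines the expected injective norm of a Gaussian tensor, uniformly in its order and shape; see \cite{DM} for earlier non-asymptotic upper bounds. For non-convex Ising models, a rate $N^{-1/4}$ with a model-dependent constant is proved in \cite{CCM}; see also \cite{BoM}.

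Our basic tool is the log-concavity of the disorder conditioned on the spins, combined with the Brascamp--Lieb inequality. This idea is due to Aronow and Lopatto \cite{AL}, and was developed for non-convex models in \cite{BCHIM,BoM,Ho}. The concavity of the free energy in the covariance, for models with a transitive symmetry, was found in \cite{BCHIM}. We prove it in our setting and deduce the first inequality in \eqref{e.main}, which is an exact counterpart of Guerra's bound \cite{Gue}.

For the second inequality, we interpolate with a decoupled model that adapts to the system, in the spirit of \cite{BaM,CCM}. Here it is selected by a minimization, and we exploit the second-order condition at the minimizer, as is done at contact points in \cite{Mou}. Three further ingredients yield the uniformity and the exponent. First, a rearrangement inequality moves the whole error into the entropy terms $S(p_s)$, so that it can be estimated one species at a time, with no reference to $\xi$. Second, the decoupled model contains a two-spin interaction, which cancels the leading part of this error. Third, conditioning on two replicas controls the tail of the overlap at all scales.

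\medskip
\noindent\textbf{Organization of the paper.} Section~\ref{s.enriched} sets up the enriched model, and Section~\ref{s.upper} proves that $F\le\cP$. Section~\ref{s.overlap} contains the estimates on the overlap. Section~\ref{s.initial} treats the decoupled model. The interpolation is carried out in Section~\ref{s.proof}. Section~\ref{s.cor} proves the corollary and the optimality of the exponent. Throughout, $C$ and the constants implied by $\lesssim$ are absolute, $|\cdot|$ is the Euclidean or Hilbert--Schmidt norm, and $\|\cdot\|_2$ is the $L^2$ norm of a random variable.

\section{Enriched model and log-concavity}\label{s.enriched}

This section defines the enriched free energy, draws the consequences of log-concavity, and introduces a variant of $S$ that keeps track of the second moment of the overlap.

\subsection{Cascades and the enriched free energy}\label{s.cascade}

Fix an integer $K$ and set $m_j:=j/K$. We identify a level $u\in(m_{j-1},m_j]$ with the index $j$, and vectors in $\R^K$ with step functions. A \emph{kernel} is a finite sum
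\[
\zeta(r,u)=\sum_k\sum_{i=1}^Kc_{k,i}\,r^k\,1_{\{u>m_{i-1}\}},\qquad c_{k,i}\ge0.
\]
Given independent standard Gaussian tensors $g_{k,i}$, let $\cH(\sigma):=\sum\sqrt{c_{k,i}}\,g_{k,i}\cdot\sigma^{\otimes k}$, where $\sigma^{\otimes k}:=\bigotimes_s\sigma_s^{\otimes k_s}$. Let $\cF_j$ be generated by the $g_{k,i}$ with $i\le j$. For $x\in\R^N$, set
\[
X_K:=\log\int e^{\cH(\sigma)+x\cdot\sigma}P(\mathrm d\sigma),\qquad X_j:=\frac1{m_j}\log\E\big[e^{m_jX_{j+1}}\mid\cF_j\big].
\]
By H\"older's inequality, each $X_j$ is convex in $(g,x)$. We take $x=0$, or $x=h$ when there is an external field, and define
\[
F(\zeta):=\E X_1-\frac12\int_0^1\big(\zeta(\one,1)-\zeta(\one,u)\big)\d u.
\]
The term $\E X_1$ is the free energy of the model coupled to a Poisson--Dirichlet cascade \cite[Theorem~2.9]{Pan}. The value of $F$ is unchanged if $K$ is replaced by a multiple, and it is additive over kernels that involve disjoint sets of species.

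Let $\bE$ be the expectation under which $(g,\sigma)$ has density $\exp(\cH(\sigma)-\frac1K\sum_jX_j)$ with respect to the Gaussian measure times $P$. Equivalently, level $j+1$ is tilted by $e^{m_j(X_{j+1}-X_j)}$, and $\sigma$ is then drawn from the Gibbs measure. Under $\bE_u$, two \emph{replicas} of $(g,\sigma)$ share the variables in $\cF_u$ and are conditionally independent given $\cF_u$.

If $\cH$ is perturbed linearly in a direction $V$, differentiating the recursion gives $X_j'=\bE[V\mid\cF_j]$ and
\begin{equation}\label{e.second}
X_j''=\bE[X_{j+1}''\mid\cF_j]+m_j\Var(X_{j+1}'\mid\cF_j)=\frac1K\sum_{i=1}^K\bE\big[\Var(V\mid\cF_{i\vee j})\mid\cF_j\big].
\end{equation}
Gaussian integration by parts gives $2\partial_{c_{k,i}}\E X_1=1-\frac1K\sum_{j\ge i}\bE_jR^k$, that is,
\begin{equation}\label{e.derivative}
\frac{\mathrm d}{\mathrm d\eta}F(\zeta+\eta\zeta')\Big|_{\eta=0}=\frac12\int_0^1\bE_u\big[\zeta'(\one,u)-\zeta'(R,u)\big]\d u.
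\end{equation}
Hence $F$ is nonnegative, nondecreasing in the coefficients, and $C^1$ up to the boundary.

For a polynomial $\xi$ and step paths $q$, we set $F(\xi,q):=F(\xi(r)+q(u)\cdot r)$. Both $F$ and $\cP$ are Lipschitz for the $\ell^1$ norm of $(c_k)$ and the $L^1$ norm of $q$. This defines $F(\xi,q)$ in general, and it suffices to prove \eqref{e.main} for polynomials and step paths.

When a species $s$ is fixed, we write $\sigma,R$ for $\sigma_s,R_s$, and set
\[
M_u:=\bE[\sigma\mid\cF_u],\quad\tau_u:=\sigma-M_u,\quad Z_u:=|\tau_u|^2,\quad p(u):=\bE_uR=\bE|M_u|^2,\quad y:=1-p.
\]
Let $\Gamma_u$ be the covariance matrix of $\sigma$ given $\cF_u$, and let
\[
A_u:=\nabla^2_{x_s}X_u,\qquad\rho(u):=\bE|A_u|^2.
\]
By \eqref{e.second},
\begin{equation}\label{e.A}
u\Gamma_u\preceq A_u\preceq\Gamma_u,\qquad\bE|\Gamma_u|^2\le\rho(u)/u^2,\qquad\bE\tr A_u=\chi_p(y(u)).
\end{equation}

\subsection{Conditioning on the spins}

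The Brascamp--Lieb inequality \cite[Theorem~4.1]{BL} states that, under a density proportional to $e^{-\Phi}$ with $\nabla^2\Phi\succeq I$, the variance of $f$ is at most the expectation of $\nabla f\cdot(\nabla^2\Phi)^{-1}\nabla f$.

Given the whole configuration, the law of $g$ under $\bE$ is of this form, with $\nabla^2\Phi=I+\int_0^1\nabla^2X_v\d v$. Under $\bE_u=\bE_j$ and given both configurations, $\Phi$ is, up to an affine term,
\[
\frac{|g|^2}2+\frac1K\sum_{i\le j}X_i+m_jX_j+\frac1K\sum_{i>j}(X_i^1+X_i^2),
\]
so that $\nabla^2\Phi\succeq I+\int_u^1(\nabla^2X_v^1+\nabla^2X_v^2)\d v$.

The group $\prod_sO(n_s)$ acts on spins and tensors and preserves all these laws. Call a function of two replicas \emph{odd} if it is invariant under this action and changes sign when the replicas are exchanged. Any two configurations are exchanged by some element of the group. Therefore an odd function has mean zero given the two configurations.

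\begin{lemma}[Concavity; compare \cite{BCHIM}]\label{l.concave}
The function $F$ is concave on the cone of kernels.
\end{lemma}

\begin{proof}
We differentiate $\E X_1$ twice in the variables $\sqrt{c_{k,i}}$, in a direction $(v_{k,i})$. Let $V:=\sum v_{k,i}\,g_{k,i}\cdot\sigma^{\otimes k}$. By \eqref{e.second}, the result is $\frac1{2K}\sum_j\bE_j(V^1-V^2)^2$. The function $V^1-V^2$ is odd and linear in $g$, and $\nabla^2\Phi\succeq I$. The result is thus at most
\[
\sum_{k,i}v_{k,i}^2\Big(1-\frac1K\sum_{j\ge i}\bE_jR^k\Big)=2\sum_{k,i}v_{k,i}^2\,\partial_{c_{k,i}}\E X_1.
\]
By the chain rule, this says that the Hessian in $(c_{k,i})$ is nonpositive.
\end{proof}

\begin{lemma}[Averages over levels]\label{l.BL}
Fix a species and a bounded function $\phi$. Then
\begin{equation}\label{e.BL1}
\Var\Big(\int\phi(v)Z_v\d v\Big)\le4\int\phi(v)^2\frac{\rho(v)}v\d v.
\end{equation}
Suppose that $f_0$ is a polynomial and that $f=\int_u^1\phi(v)f_0(\sigma^1,\sigma^2,M_v^1,M_v^2)\d v$ is odd. For every event $B$ determined by the two configurations,
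\begin{equation}\label{e.BL2}
\bE_u[1_Bf^2]\le\sum_{l=1,2}\int_u^1\phi(v)^2\,\bE_u\big[1_B\,\nabla_{M^l}f_0\cdot A_v^l\nabla_{M^l}f_0\big]\d v.
\end{equation}
\end{lemma}

\begin{proof}
Since $M_v=\nabla_{x_s}X_v$ and $X_v$ is convex in $(g,x)$, we have $(e\cdot\partial_\gamma M_v)^2\le(e\cdot A_ve)\,\partial_\gamma^2X_v$ for each vector $e$ and each direction $\gamma$ of the Gaussian space. By Cauchy--Schwarz,
\[
(\partial_\gamma f)^2\le\partial^2_\gamma\Phi\,\sum_l\int_u^1\phi^2\,\nabla_{M^l}f_0\cdot A_v^l\nabla_{M^l}f_0\d v.
\]
The last factor therefore bounds $\nabla f\cdot(\nabla^2\Phi)^{-1}\nabla f$, which proves \eqref{e.BL2}. The proof of \eqref{e.BL1} is the same with one replica. In that case the conditional mean is constant by transitivity, and $\bE[\tau_v\cdot A_v\tau_v]=\bE\tr A_v\Gamma_v\le\rho(v)/v$.
\end{proof}

\subsection{The entropy functionals}\label{s.entropy}

The definitions of $\chi=\chi_p$ and $S(p)$ make sense for every $p\in[0,1)^K$, monotone or not. Write $y=1-p$. The function $\chi$ is concave and nondecreasing, with right derivative $m(z):=|\{y>z\}|$, and $\int_0^1\chi=\frac12\int_0^1(1-p^2)$. The function $S$ is $C^1$, with $L^2$ gradient $u\mapsto\frac12\int_{y(u)}^1\chi^{-2}$. If $y\le y_0$ on a set of measure $\eta$, then
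\begin{equation}\label{e.Sbounds}
\frac1{\chi(1)}\le4S(p)+2,\qquad S(p)\ge\frac\eta4\log\frac1{2y_0}.
\end{equation}
For the first bound, integrate over $[\frac12,1]$ only. For the second, note that $\chi(z)\le(1-\eta/2)z$ when $z\ge2y_0$. In particular, $S$ has compact sublevel sets in $[0,1)^K$.

Let $\mathcal D$ be the convex set of pairs $\nu=(p,\pi)$ with $p\in[0,1)^K$ and $\int p^2\le\pi\le1$. For $\kappa\in(0,1)$, define $\chi_*\in(0,\chi(1)]$ by
\begin{equation}\label{e.chistar}
\int_0^1(\chi-\chi_*)_+=\frac{1-\kappa}2\Big(\pi-\int_0^1p^2\Big),
\end{equation}
and set
\[
\hat\chi:=\chi\wedge\chi_*,\qquad S_\kappa(\nu):=\frac12\int_0^1\Big(\frac1{\hat\chi}-\frac1z\Big)\d z,\qquad\omega:=\frac1{\hat\chi^2}-\frac{1-\kappa}{\chi_*^2}\ge\frac\kappa{\hat\chi^2}.
\]
The function $S_\kappa$ is continuous in $\nu$ and nonincreasing in $\kappa$. It satisfies $S_\kappa(\nu)\ge S(p)$, with equality if $\pi=\int p^2$. As in \eqref{e.Sbounds}, we have $1/\chi_*\le4S_\kappa(\nu)+2$.

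\begin{lemma}[Convexity of $S_\kappa$]\label{l.Skappa}
Let $W(r):=\int_0^1\omega(z)(z-1+r)_+\d z$, so that $W'(0)=0$ and $W''(r)=\omega(1-r)$. For every $\nu'=(p',\pi')\in\mathcal D$,
\begin{equation}\label{e.tangent}
S_\kappa(\nu')\ge S_\kappa(\nu)+\frac12\int_0^1\big(W(p')-W(p)\big)\d u+\frac{1-\kappa}{4\chi_*^2}(\pi'-\pi).
\end{equation}
Moreover, $S_\kappa$ is strictly convex and $C^1$, with gradient $\big(\frac12W'(p),\frac{1-\kappa}{4\chi_*^2}\big)$.
\end{lemma}

\begin{proof}
Primes refer to $\nu'$ in this proof. By convexity of the inverse,
\[
2S_\kappa(\nu')-2S_\kappa(\nu)\ge\int(\hat\chi^{-2}-\chi_*^{-2})(\hat\chi-\hat\chi')+\chi_*^{-2}\int(\hat\chi-\hat\chi').
\]
The first weight is nonnegative and vanishes where $\hat\chi\ne\chi$, so the first integral decreases if we remove the hats from $\hat\chi-\hat\chi'$. In the second, we use $\int\hat\chi=\kappa\int\chi+\frac{1-\kappa}2(1-\pi)$. This gives \eqref{e.tangent}. Linearizing $W$ produces a subgradient that depends continuously on $\nu$. Equality in the linearized bound forces $p'=p$ and $\hat\chi'=\hat\chi$, hence $\nu'=\nu$.
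\end{proof}

\section{The one-sided bound}\label{s.upper}

We apply concavity at a linear model whose mean overlaps are prescribed.

\begin{proposition}[Upper bound]\label{p.upper}
We have $F(\xi,q)\le\cP(\xi,q)$.
\end{proposition}

\begin{proof}
In Steps 1 to 3, we consider one species and a kernel $q(u)r$, with free energy $F(q)$.

\step{Step 1: The field is bounded in terms of the overlap.}
Set $p_0=q_0=0$ and $M_0=0$, and let $\chi_j:=\chi_p(y_j)$. Suppose that $\delta:=q_{j+1}-q_j>0$. Given $\cF_j$, the field $h$ added at level $j+1$ has density proportional to $\exp(m_jX_{j+1}-|h|^2/2\delta)$. Let $U:=h/\delta-m_jM_{j+1}$. Integration by parts and \eqref{e.A} give
\[
\bE[U\cdot(M_{j+1}-M_j)]=\chi_{j+1},\qquad\bE|U|^2=n_s/\delta-m_j\chi_{j+1}.
\]
Since $\chi_j=\chi_{j+1}+m_j(p_{j+1}-p_j)$, Cauchy--Schwarz yields
\[
\delta\le n_s\frac{p_{j+1}-p_j}{\chi_j\chi_{j+1}}=n_s\int_{y_{j+1}}^{y_j}\chi_p^{-2}.
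\]
Summing over $j$, we obtain $q\le2n_s\nabla S(p)$.

\step{Step 2: Prescribing the overlap.}
Fix a step path $\bar p\in\cQ$ with $\bar p(1)<1$. For $\theta\in[0,1]$, let
\[
\Theta(\theta):=\sup_q\Big\{F(q)-\frac12\int q(1-\theta\bar p)\Big\},
\]
where $q$ ranges over step paths in $\cQ$. Bounding $X_K$ by the sum of the norms of the fields and using Gaussian concentration gives $F(q)\le\sum_j\sqrt{n_s(q_j-q_{j-1})}$. Hence the supremum is attained at some $q^\theta$, whose mean overlap we call $p$.

The path $p$ jumps only where $q^\theta$ does, so both $\theta\bar p$ and $-p$ are feasible directions at $q^\theta$. Adding the two first-order conditions gives $\int(\theta\bar p-p)^2\le0$, that is, $p=\theta\bar p$. By Step~1, the subgradient $\frac12\int q^\theta\bar p$ of the convex function $\Theta$ is at most $n_s\frac{\mathrm d}{\mathrm d\theta}S(\theta\bar p)$. Also $\Theta(0)=0$ by \eqref{e.derivative}. Thus $\Theta(1)\le n_sS(\bar p)$.

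\step{Step 3: Higher moments.}
We claim that $\bE_uR^k\ge p(u)^k$. Only odd $k$ requires an argument. Each $X_j$ is a radial function of the field accumulated up to level $j$. Condition on the norms of these accumulated fields, in both replicas. Their directions then link $\sigma^1$ to $\sigma^2$ by a Markov chain on the sphere, with transition densities proportional to $e^{c\,e\cdot e'}$ for some $c\ge0$.

Kernels that are nondecreasing functions of $e\cdot e'$ are stable under composition. To compare two endpoints, pair each intermediate point with its mirror image in their bisecting hyperplane. Hence $\varphi:=\bE_u[\operatorname{sign}R\mid|R|]$ lies in $[0,1]$, and
\[
\bE_uR^k=\bE_u[|R|^k\varphi]\ge\bE_u(|R|\varphi)^k\ge p(u)^k.
\]

\step{Step 4: Conclusion.}
Let $\bar p$ be a family of step paths that is admissible in \eqref{e.P}. For each $s$, let $q^1_s$ be the maximizer of Step~2 at $\theta=1$, and set $\zeta_0:=q^1(u)\cdot r$. Under the measures $\bE_u$ of $\zeta_0$, the species are independent, so $\bE_u\xi(R)\ge\xi(\bar p(u))$. By Lemma~\ref{l.concave} and \eqref{e.derivative},
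\[
F(\xi,q)\le F(\zeta_0)-\frac12\int q^1\cdot(\one-\bar p)+\frac12\int\big(\xi(\one)-\xi(\bar p)+q\cdot(\one-\bar p)\big).
\]
The first two terms add up to at most $\sum_sn_sS(\bar p_s)$. We conclude by refining the grid.
\end{proof}

\section{Fluctuations of the overlap}\label{s.overlap}

In this section, the kernel is arbitrary and we fix a species with $n_s\ge2$. We set $\nu:=(p,\pi)$, where $\pi:=\int_0^1\bE_uR^2\d u$. We denote by $\tilde p$ the quantile function of $|R|$ under $\int_0^1\bE_u\d u$. Our goal is to show that a bound on $\rho$ controls the entropy of the law of $|R|$.

\begin{proposition}[Entropy comparison]\label{p.entropy}
There are absolute constants $\Lambda_0,C_1$ with the following property. Let $\Lambda\ge\Lambda_0$, $\kappa:=(\Lambda^{-1}\log\Lambda)^{1/3}$ and $\eps:=C_1\kappa^2$. If
\begin{equation}\label{e.hyp}
\rho(u)\le\frac2{\Lambda\,\omega(y(u))}\qquad\text{for all }u\le1-\Lambda^{-1},
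\end{equation}
then the path $p^\sharp(u):=\tilde p((1-\eps)u)$ satisfies $S_\kappa(\nu)\ge(1-6\eps)S(p^\sharp)-2\eps$.
\end{proposition}

\subsection{Variance and tail estimates}

\begin{lemma}[Variance]\label{l.var}
Let $\delta\le\min(u/2,1-u)$, and assume that $\rho\le\vartheta$ on $[u-\delta,u+\delta]$. Then
\[
\bE_u(R-p(u))^2\lesssim\varsigma^2:=\frac\vartheta{u\delta}+\big(y(u-\delta)-y(u+\delta)\big)^2.
\]
\end{lemma}

\begin{proof}
Let $Z_-$ and $Z_+$ be the averages of $Z_v$ over $[u-\delta,u]$ and $[u,u+\delta]$. By \eqref{e.BL1} and \eqref{e.A}, we have $\|Z_\pm-y(u)\|_2\lesssim\varsigma$ and $\|\Gamma_u\|_2\le\varsigma$. Let $D$ and $B$ be the averages of $M_u-M_v$ and $|M_u-M_v|^2$ over $v\in[u-\delta,u]$. They are $\cF_u$-measurable, $|D|^2\le B$, and
\[
Z_-=Z_u+B+2D\cdot\tau_u.
\]
Since $\bE[Z_+\mid\cF_u]\le\bE[Z_u\mid\cF_u]$, we get $0\le B\le\bE[Z_--Z_+\mid\cF_u]$, so $\|B\|_2\lesssim\varsigma$. Next, $\bE(D\cdot\tau_u)^2\le\bE[B|\Gamma_u|]\lesssim\varsigma^2$. Hence $\|Z_u-y(u)\|_2\lesssim\varsigma$. Finally, $1-R=\frac12(Z_u^1+Z_u^2)-\tau_u^1\cdot\tau_u^2$ and $\bE_u(\tau_u^1\cdot\tau_u^2)^2=\bE|\Gamma_u|^2$.
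\end{proof}

The next lemma makes no assumption on $\rho$ near the level at which the replicas separate.

\begin{lemma}[Tail]\label{l.tail}
Let $\delta\le v/4$, $u\le v-2\delta$ and $0<z\le y(v)$. Assume that $z^2\rho/y^2\le\vartheta$ on $[v-2\delta,v]$. Then
\[
\bE_u(z-1+|R|)_+^2\lesssim\vartheta\,v^{-1/2}\delta^{-3/2}.
\]
\end{lemma}

\begin{proof}
We bound $\bE_u(z-1+R)_+^2$. The same proof applies to $-R$, after changing the signs of $\sigma^2$ and $M^2$. Set $I:=[v-2\delta,v-\delta]$, $I':=[v-\delta,v]$ and $\phi:=z/(\delta y)$. On either interval, $\int\phi\le1$, $\int\phi y=z$ and $\phi\sqrt\rho\le\sqrt\vartheta/\delta$. By \eqref{e.BL1}, on either interval,
\begin{equation}\label{e.Zbar}
\Big\|\int\phi Z_w\d w-z\Big\|_2^2\lesssim\frac\vartheta{v\delta}.
\end{equation}
We use repeatedly that, for $w\ge u$, the vector $\tau_w^l$ is centered with covariance $\Gamma_w^l$, conditionally on $\cF_w^l$ and on the whole other replica.

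\step{Step 1: Reduction to an odd function.}
At a level $w\in I$, set $D:=M^1-M^2$, $a_1:=D\cdot\tau^1$, $a_2:=-D\cdot\tau^2$ and $b_l:=a_l^2/|D|^2$, with $0/0=0$. Then
\begin{equation}\label{e.expand}
1-R=\tfrac12(Z^1+Z^2)-\tau^1\cdot\tau^2+\tfrac12|D|^2+a_1+a_2.
\end{equation}
A bar denotes integration over $I$ against $\phi$. The numbers $c_l:=\bar a_l+\frac14\overline{|D|^2}$ satisfy $c_l\ge-\bar b_l$, and $c_1+c_2=2\max_lc_l-|\bar a_1-\bar a_2|$. Since $1-R\ge0$ and $\int_I\phi\le1$, we deduce that
\[
1-R\ge\tfrac12(\bar Z^1+\bar Z^2)-\overline{\tau^1\cdot\tau^2}-2\sqrt{\bar b_1\bar b_2}-|\bar a_1-\bar a_2|.
\]
Integrating out the spin attached to the later level first, we find
\[
\bE_u[b_1(w)b_2(w')]\le\bE_u\big[|\Gamma_w^1||\Gamma_{w'}^2|\big].
\]
Also $\bE_u(\tau^1_w\cdot\tau^2_w)^2\le\bE|\Gamma_w|^2$. By \eqref{e.A}, the two middle terms thus have $L^2$ norm $\lesssim\sqrt\vartheta/v$. In view of \eqref{e.Zbar}, it remains to bound $\bE_u[1_B(\bar a_1-\bar a_2)^2]$, where $B:=\{1-R<z\}$.

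\step{Step 2: The odd function.}
The function $a_1-a_2=D\cdot(\tau^1+\tau^2)$ is odd, and its gradients in $M^1$ and $M^2$ are $\pm(\tau^1+\tau^2)-D$. By \eqref{e.BL2},
\begin{equation}\label{e.odd}
\bE_u[1_B(\bar a_1-\bar a_2)^2]\lesssim\int_I\phi^2\Big(\frac{\rho(w)}v+\sum_l\bE_u\big[1_B|D|^2|A_w^l|\big]\Big)\d w.
\end{equation}
On $B$, the identity \eqref{e.expand} and the bound $a_l\ge-\frac18|D|^2-2b_l$ give
\[
|D|^2\lesssim(z-Z_w^1)_++(z-Z_w^2)_++|\tau^1\cdot\tau^2|+b_1+b_2.
\]
After multiplication by $|A_w^l|$, the last three terms have expectation $\lesssim\rho(w)/v$. For the first two, let $w'\in I'$, and let $e$ be a unit vector along $M_{w'}-M_w$. Then $Z_w\ge Z_{w'}-(e\cdot\tau_{w'})^2$. Integrating over $I'$ against $\phi$ and using \eqref{e.Zbar}, we obtain
\[
\bE_u\big[(z-Z_w^i)_+|A_w^l|\big]\lesssim\sqrt{\rho(w)}\Big(\sqrt{\frac\vartheta{v\delta}}+\frac{\sqrt\vartheta}v\Big).
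\]
The right side of \eqref{e.odd} is therefore $\lesssim\frac\vartheta{v\delta}+\frac{\sqrt\vartheta}\delta\sqrt{\frac\vartheta{v\delta}}$, as required.
\end{proof}

\subsection{Proof of Proposition~\ref{p.entropy}}

Write $\chi:=\chi_p$ and $\tilde\chi:=\chi_{\tilde p}$. Jensen's inequality gives $\tilde\chi\le\chi$. Set
\[
\cE(z):=\int_0^z(\chi-\tilde\chi),\qquad\gamma:=\chi(1)-\chi_*.
\]
The right side of \eqref{e.chistar} equals $(1-\kappa)\cE(1)$.

\step{Step 1: The main estimate.}
We show that, for $z\in(0,1]$ and $v>0$ with $m(z)\le v\le\chi(z)/z$,
\begin{equation}\label{e.star}
\cE(z)\lesssim\frac{B(z)}v+v\,(z-y(v))_+^2,\qquad B(z):=\kappa^2\chi(z)^2+\Big(1\wedge\frac{\chi(z)}{\chi_*}\Big)^2(\kappa^2\chi_*^2\gamma)^{2/3}.
\end{equation}
We have $\cE(z)=\int_0^1e(u)\d u$, where $2e(u):=\bE_u(z-1+|R|)_+^2-(z-y(u))_+^2$. Moreover,
\begin{equation}\label{e.e}
e(u)\le z\,(y(u)\wedge z)\le\frac{\chi(z)^2}{uv},\qquad e(u)\le\Big(1\wedge\frac{\chi(z)}{\chi(y(u))}\Big)^2\,\bE_u(R-p(u))^2.
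\end{equation}
For $y\le z$, the last bound is Taylor's formula. For $y>z$, it follows from $(z-1+|R|)_+\le\frac zy|R-p|$ and the concavity of $\chi$.

Let $v':=(1-\Lambda^{-1})v$. By \eqref{e.e}, the levels in $[v',v]\cup[1-\Lambda^{-1},1]$ contribute $\lesssim\chi(z)^2/(\Lambda v)$, and we discard them. Call a level $u$ \emph{deep} if $\chi(y(u))\le\chi_*/2$. At such a level, $\frac34\le\omega(y)\chi(y)^2\le1$, and all later levels are deep. We split the remaining levels into three groups.

\smallskip
(a) \emph{The levels $u\le v/2$.} Apply Lemma~\ref{l.tail} with $v'$, $z\wedge y(v)$ and $\delta=v/8$. Since $\omega\ge\kappa\chi^{-2}$ and $\chi(y)/y$ is nonincreasing, \eqref{e.hyp} allows $\vartheta=2\chi(z)^2/(\Lambda\kappa)\le2\kappa^2\chi(z)^2$. Hence $e(u)\lesssim(z-y(v))_+^2+\kappa^2\chi(z)^2/v^2$.

\smallskip
(b) \emph{The deep levels in $(v/2,v')$.} The same lemma, now with $\delta=(v'-u)/2$ and $\vartheta=3\chi(z)^2/\Lambda$, and \eqref{e.e} give
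\[
e(u)\lesssim(z-y(v))_+^2+\frac{\chi(z)^2}{v^2}\min\big(1,\Lambda^{-1}(v/\delta)^{3/2}\big).
\]
The integral of the last term is $\lesssim\Lambda^{-2/3}\chi(z)^2/v$.

\smallskip
(c) \emph{The non-deep levels above $v/2$, and the deep levels above $v$.} Cut each of these two intervals into cells $J$ by the conditions
\[
u\in(w,2w],\qquad2^k\le\kappa^{-1}\chi_*^2\,\omega(y(u))<2^{k+1},
\]
where $w\in\{v/2,v,2v,\dots\}$ and $k\ge0$. On $J$, we have $\rho\le\rho_k:=2^{1-k}\chi_*^2/(\Lambda\kappa)$. Let $\Delta$ be the oscillation of $\chi\circ y$ on $J$. The oscillation of $y$ on $J$ is then at most $\Delta/w$.

Let $\mathcal M(u)$ be the supremum of $\delta^{-1}(y(u-\delta)-y(u+\delta))$ over $\delta<\operatorname{dist}(u,J^c)$. The weak $(1,1)$ maximal inequality gives $\int_J\mathcal M^{2/3}\lesssim|J|^{1/3}(\Delta/w)^{2/3}$. Optimizing over $\delta$ in Lemma~\ref{l.var} gives
\[
\bE_u(R-p(u))^2\lesssim\Big(\frac{\rho_k\mathcal M(u)}w\Big)^{2/3}+\frac{\rho_k}{w\operatorname{dist}(u,J^c)}.
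\]
Let $\theta$ be an upper bound on $J$ for the squared factor in \eqref{e.e}. The two bounds in \eqref{e.e} yield
\begin{equation}\label{e.cell}
\int_Je\lesssim\frac\theta w\Big(\frac{|J|}w\Big)^{1/3}(\rho_k\Delta)^{2/3}+\frac{\theta\rho_k}w\log\Big(2+\frac{w\chi(z)^2}{v\theta\rho_k}\Big).
\end{equation}

For non-deep cells, take $\theta=4(1\wedge\chi(z)/\chi_*)^2$. Here $2^k\le4/\kappa$, so $k$ takes $O(\log\Lambda)$ values. The inequality $\chi_*^2\omega-\kappa\ge1-\hat\chi/\chi_*$ gives $\Delta\le2^{k+1}\kappa\chi_*+\gamma1_{\{k=0\}}$. Hence
\[
\rho_k\Delta\lesssim\chi_*^3/\Lambda+\kappa^2\chi_*^2\gamma1_{\{k=0\}}.
\]
For fixed $w$, H\"older's inequality gives $\sum_k(|J|/w)^{1/3}\lesssim(\log\Lambda)^{2/3}$. Since $\log\Lambda/(\Lambda\kappa)=\kappa^2$, the sum of \eqref{e.cell} over $k$ is $\lesssim w^{-1}B(z)\log(2+w/v)$.

For deep cells, take $\theta=1$. On such a cell, $\chi(y)$ is comparable to $\chi_k:=(\Lambda\rho_k)^{1/2}$, so $\Delta\lesssim\chi_k$. Also $\chi_k\lesssim\chi(z)$, because $u>v\ge m(z)$ implies $y(u)\le z$. The right side of \eqref{e.cell} is thus at most a constant times
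\[
\frac{\chi_k^2}w\Big(\Lambda^{-2/3}+\Lambda^{-1}\log\Big(2+\frac{\Lambda w\chi(z)^2}{v\chi_k^2}\Big)\Big).
\]
As $\chi_k$ decays geometrically, the sum over $k$ obeys the same bound as before. Summing over $w$ proves \eqref{e.star}.

\step{Step 2: Pointwise bounds.}
Let $z_1<z$, with $\Delta:=\chi(z)-\chi(z_1)>0$. By concavity, $v:=\Delta/(z-z_1)$ is allowed in \eqref{e.star}, and $v\le m(z_1)$, so that $y(v)>z_1$. Therefore
\begin{equation}\label{e.chord}
\frac{\cE(z)}{z-z_1}\le C\Big(\frac{B(z)}\Delta+\Delta\Big).
\end{equation}
First take $z=1$ and $\Delta=\gamma/(4C)$, assuming $C\ge1$ and $\gamma>0$. By \eqref{e.chistar}, the left side is at least $\gamma/2$. Hence $\gamma^2\lesssim B(1)$, which gives $\gamma\lesssim\kappa\chi(1)$. If $\Lambda_0$ is large, it follows that $\gamma\lesssim\kappa\chi_*$, and so $B(z)\lesssim\kappa^2\chi(z)^2$ for all $z$.

Now take any $z$, and $\Delta=\kappa\chi(z)$. The left side of \eqref{e.chord} is at least $\chi(z_1)-\tilde\chi(z)$, so $\chi-\tilde\chi\lesssim\kappa\chi$. Using also \eqref{e.star} with $v=m(z)$, we have shown that
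\begin{equation}\label{e.pointwise}
|\hat\chi-\tilde\chi|\lesssim\kappa\hat\chi,\qquad\cE(1)\lesssim\kappa\chi_*,\qquad m\,\cE\lesssim\kappa^2\chi^2.
\end{equation}

\step{Step 3: Conclusion.}
Let $\hat\cE(z):=\int_0^z(\hat\chi-\tilde\chi)$. This function equals $\cE$ as long as $\chi\le\chi_*$, it is concave afterwards, and $\hat\cE(1)=\kappa\cE(1)$ by \eqref{e.chistar}. In particular, $\hat\cE\ge0$. By \eqref{e.pointwise},
\[
\frac1{\tilde\chi}\le\frac{1+C\kappa^2}{\hat\chi}+\frac{\hat\cE'}{\hat\chi^2}.
\]
For every $z_*>0$, integration by parts gives
\[
\int_{z_*}^1\frac{\hat\cE'}{\hat\chi^2}\le\frac{\kappa\cE(1)}{\chi_*^2}+\int_{z_*}^1\frac{2m\cE}{\chi^3}1_{\{\chi<\chi_*\}}\lesssim\kappa^2\Big(\frac1{\chi_*}+\int_{z_*}^1\frac1{\hat\chi}\Big).
\]
We can therefore fix $C_1$ so that
\begin{equation}\label{e.almost}
\int_{z_*}^1\Big(\frac{1-\eps}{\tilde\chi}-\frac1z\Big)\le2S_\kappa(\nu)+\frac\eps{\chi_*}\le(2+4\eps)S_\kappa(\nu)+2\eps.
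\end{equation}
We then increase $\Lambda_0$ so that $\eps\le1/6$.

Take $z_*:=1-p^\sharp(1)$, which is positive since $|R|<1$ almost surely, and let $\chi^\sharp:=\chi_{p^\sharp}$. For $z\le z_*$, we have $\chi^\sharp(z)=z$. For $z\ge z_*$, we have $\chi^\sharp\ge z_*$ and $0\le\tilde\chi-(1-\eps)\chi^\sharp\le\eps z_*$. Consequently,
\[
\frac1{\chi^\sharp}-\frac{1-\eps}{\tilde\chi}\le\frac{2\eps z_*}{(\chi^\sharp)^2}\le\frac{2\eps z_*}{z^2}+4\eps\Big(\frac1{\chi^\sharp}-\frac1z\Big).
\]
Integrating over $[z_*,1]$ and adding \eqref{e.almost}, we find $(1-4\eps)S(p^\sharp)\le(1+2\eps)S_\kappa(\nu)+2\eps$. This implies the proposition.\qed

\section{The quadratic initial condition}\label{s.initial}

This section concerns a single species, of size $n$. Let $\mathcal K$ be the cone of pairs $\zeta=(q,a)$, where $q\in\cQ$ is a step path and $a\ge0$. We identify $\zeta$ with the kernel $q(u)r+\frac a2r^2$. For $\nu=(p,\pi)$ and $\mu>0$, set
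\[
\ell(\zeta,\nu):=\frac12\int q(1-p)+\frac a4(1-\pi),\qquad\Psi_\mu(\zeta):=\min_{p\in[0,1)^K}\Big\{\ell\big(\zeta,(p,\textstyle\int p^2)\big)+\mu S(p)\Big\}.
\]

\begin{proposition}[Initial condition]\label{p.initial}
There is an absolute constant $C_0\ge1$ such that, whenever $n>C_0n^{1/3}$ and $\zeta\in\mathcal K$,
\[
F(\zeta)\ge\Psi_{n-C_0n^{1/3}}(\zeta)-C_0n^{1/3}.
\]
\end{proposition}

Put $d:=n-1$. The two-spin Hamiltonian is $H_2(\sigma)=\frac12\sqrt a\,\sigma\cdot G\sigma$, where $G$ is a GOE matrix with off-diagonal variance $1$. Let $\lambda_1\ge\dots\ge\lambda_n$ be its eigenvalues.

\begin{lemma}[Spectral estimate]\label{l.goe}
For all $a,b\ge0$, there is a unit vector $l\in\R^d$ such that
\[
\sqrt b\sum_il_i+\frac{\sqrt a}2\sum_il_i^2\,\E\lambda_{i+1}\ge\sqrt{d(a+b)}-C\sqrt a\,d^{-1/6}.
\]
\end{lemma}

\begin{proof}
We may assume that $a=1$. By \cite{DE}, the spectrum of $G$ has the same law as that of a symmetric tridiagonal matrix with centered diagonal, whose off-diagonal entries are chi variables with $j=d,\dots,1$ degrees of freedom. These have means at least $\sqrt{j-1}$.

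The sum of the $k$ largest eigenvalues is a convex function of the matrix, and it is even in each off-diagonal entry. Its expectation is thus at least its value for zero diagonal and off-diagonal entries $\sqrt{d-1},\dots,1,0$. The eigenvalues of that matrix are the zeros $x_1>\dots>x_d$ of the Hermite polynomial $\mathrm{He}_d$, together with $x_{d+1}:=0$.

The function $e^{-x^2/4}\mathrm{He}_d(x)$ solves $\psi''+(d+\frac12-\frac{x^2}4)\psi=0$. The coefficient exceeds $d^{1/3}$ for $|x|\le2\sqrt d-2d^{-1/6}$. Since $x_d\ge-2\sqrt d$, Sturm's comparison theorem gives $x_k\ge2\sqrt d-Ckd^{-1/6}$ for all $k$. The Sudakov--Fernique inequality gives $\E\lambda_1\le2\sqrt n$. Hence
\[
\sum_{i\le k}\E\lambda_{i+1}\ge\sum_{i\le k}(x_i-Cd^{-1/6}),\qquad k\le d.
\]
By Abel summation, it suffices to prove the lemma with $x_i$ in place of $\E\lambda_{i+1}$, and with $l$ nonnegative and nonincreasing.

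Let $g(z):=\sum_{i\le d}(z-x_i)^{-1}$ and $f(b):=\frac12\inf_{z>x_1}(z+bg(z))$. For $b>0$, the minimizer satisfies $bg'(z)=-1$, and the unit vector $l_i=\sqrt b/(z-x_i)$ achieves the value $f(b)$. The first basis vector achieves $f(0)=x_1/2$. Hermite's equation reads $g'+g^2-zg+d=0$. For $b\ge d^{-1/3}$, it gives
\[
f(b)=\frac12\Big((1+b)g+\frac{d-1/b}g\Big)\ge\sqrt{(1+b)(d-1/b)}\ge\sqrt{d(1+b)}-Cd^{-1/6}.
\]
The final bound also holds at $b=0$. It extends to $[0,d^{-1/3}]$, because $f$ is concave and $\sqrt{d(1+b)}$ is within $d^{-1/6}$ of an affine function on this interval.
\end{proof}

We now combine the control representation of the Parisi equation \cite{AC} with a martingale that moves orthogonally to its position, as in Subag's algorithm \cite{Sub}.

\begin{proof}[Proof of Proposition~\ref{p.initial}]
\emph{Step 1: The optimal path.}
Let $p$ attain $\Psi_d(\zeta)$. By rearrangement, we may assume that $p$ is nondecreasing. The first-order conditions are
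\[
q_j+ap_j=d\int_{y_j}^1\chi^{-2}.
\]
They also hold when $p_j=0$, since optimality then forces $q_j=0$. We claim that $a\le d/\chi(1)^2$. If $p_1>0$, this follows from the condition for $j=1$. If $p_1=0$, the derivative in $p_1$ at a small value $r$ is $\frac r{2K}(d/\chi(1)^2-a+o(1))$, and the claim follows again.

In the rest of the proof, $\chi$ and $m$ are evaluated at $1-r$. Set $b(r):=d/\chi^2-a\ge0$, so that $q_j=\int_0^{p_j}b$. Fubini's theorem gives $\int q(1-p)=\int_0^1b\,(\chi-(1-r)m)\d r$. Consequently,
\begin{equation}\label{e.Psid}
\Psi_d(\zeta)=\int_0^1\Big(\frac d\chi-\frac{(1-r)mb}2-\frac d{2(1-r)}\Big)\d r.
\end{equation}

\step{Step 2: The control.}
Fix $r_1\in(p_K,1)$. Given $G$, let $U$ solve $\partial_rU+\frac b2(\Delta U+m|\nabla U|^2)=0$ on $[0,r_1]\times\R^n$, with
\[
U(r_1,x)=\log\int e^{x\cdot\sigma+H_2(\sigma)}P(\mathrm d\sigma)-\frac12\int_0^{r_1}mb.
\]
By the Cole--Hopf transform, $F(\zeta)=\E U(0,0)$. Indeed, the interval $[p_K,r_1]$, on which $m=1$, only contributes a constant.

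Let $B$ be a Brownian motion. Starting from zero, set
\[
\mathrm dM=L\d B,\qquad\mathrm dx=mbM\d r+\sqrt b\d B,\qquad L:=\sum_{i\le d}l_i(r)\,e_ie_i^{\mathsf T}.
\]
Here $l(r)$ is given by Lemma~\ref{l.goe} with $b=b(r)$. To define the $e_i$, fix a grid of mesh $\eta$, and let $r'$ be the last grid point before $r$. The $e_i$ are the ordered orthonormal eigenvectors of the compression of $G$ to a hyperplane orthogonal to $M_{r'}$. Since $\tr L^2=1$ and $LM_{r'}=0$, we have $\E|M_r|^2=r$ and $\Var|M_{r_1}|^2\le4\eta$. It\^o's formula, eigenvalue interlacing and the identity $\sqrt{d(a+b)}=d/\chi$ give
\begin{gather*}
F(\zeta)\ge\E U(r_1,x_{r_1})-\frac12\int_0^{r_1}rmb\d r,\\
\E\big[x_{r_1}\cdot M_{r_1}+H_2(M_{r_1})\big]\ge\int_0^{r_1}\Big(rmb+\frac d\chi\Big)\d r-C\sqrt a\,d^{-1/6}.
\end{gather*}

\step{Step 3: The terminal value.}
Suppose that $|M|^2=r_1$. The spherical cap with barycenter $M$ contains $\{\sigma\cdot M\ge r_1\}$, whose measure is at least $(1-r_1)^{d/2}/(Cn)$. Jensen's inequality on this cap gives
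\[
\log\int e^{x\cdot\sigma+H_2(\sigma)}P(\mathrm d\sigma)\ge x\cdot M+H_2(M)-\sqrt a\,|G|(1-r_1)+\frac d2\log(1-r_1)-\log(Cn).
\]
Apply this to $M_{r_1}$ rescaled to have norm $\sqrt{r_1}$. The effect of the rescaling vanishes as $\eta\to0$. Letting next $r_1\to1$ and comparing with \eqref{e.Psid}, we get
\[
F(\zeta)\ge\Psi_d(\zeta)-C\sqrt a\,d^{-1/6}-\log(Cn).
\]
Since $\sqrt a\le\sqrt d\,(4S(p)+2)$ by \eqref{e.Sbounds}, the proposition follows.
\end{proof}

\section{Proof of the main result}\label{s.proof}

We prove the second inequality in \eqref{e.main}. Denote the given path by $q^\circ$, and set
\[
\zeta^\circ:=\xi(r)+q^\circ(u)\cdot r,\qquad\cP:=\cP(\xi,q^\circ),\qquad\mathcal B:=\cP+N+\sum_sq^\circ_s(1).
\]
Since $F\ge0$, we may assume that $n$ exceeds a large absolute constant. The integer $K$ will be taken large in terms of $n$ and $\cP$.

\step{Step 1: The interpolation.}
For $\zeta\in\mathcal K$, let
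\[
\Pi_{\mu,\kappa}(\zeta):=\min_{\nu\in\mathcal D}\{\ell(\zeta,\nu)+\mu S_\kappa(\nu)\}\le\Psi_\mu(\zeta).
\]
The minimizer is unique by Lemma~\ref{l.Skappa}, so $\Pi$ is differentiable in $(\zeta,\mu)$. Put $\eps_0:=C_0n^{-2/3}$ and $t_1:=1-2\eps_0-\Lambda_0/n$. For $t\in[0,t_1]$, set
\[
\lambda:=1-2\eps_0-t,\qquad\Lambda:=\lambda n\ge\Lambda_0,\qquad\kappa:=(\Lambda^{-1}\log\Lambda)^{1/3},
\]
and define
\[
T(t):=\inf_{(\zeta_s)\in\mathcal K^\sS}\Big\{F\Big(t\zeta^\circ+\sum_s\zeta_s(r_s,u)\Big)-\sum_s\Pi_{\lambda n_s,\kappa}(\zeta_s)\Big\}.
\]
As $t$ grows, $\lambda$ decreases and $\kappa$ increases, so $T$ is nondecreasing. Taking $\zeta_s=0$ gives $T(t_1)\le F(\zeta^\circ)$.

By the monotonicity of $F$ and Proposition~\ref{p.initial}, the expression in braces is at least
\[
\sum_s\big(\Psi_{(1-\eps_0)n_s}-\Psi_{\lambda n_s}\big)(\zeta_s)-\eps_0N\ge\eps_0\sum_sn_sS(\bar p_s)-\eps_0N,
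\]
where $\bar p_s$ attains $\Psi_{(1-\eps_0)n_s}(\zeta_s)$. Hence $T(0)\ge-\eps_0N$. Testing with constant paths shows that $\Psi_\mu(\zeta)=o(|\zeta|)$. This forces $\max\bar p_s\to1$, and so $S(\bar p_s)\to\infty$, as $|\zeta_s|\to\infty$. The infimum defining $T(t)$ is therefore attained.

Fix $t$ and a minimizer. For the corresponding model, let $\nu_s=(p_s,\pi_s)$ and $\tilde p_s$ be as in Section~\ref{s.overlap}. In Steps 2 and 3, we fix $s$, drop it from the notation, and write $\zeta=(q,a)$ and $\mu:=\lambda n_s\ge\Lambda$.

\step{Step 2: First-order conditions.}
Let $\nu'$ attain $\Pi_{\mu,\kappa}(\zeta)$. Let $W$ and $\chi_*$ be associated with $\nu$. Since $p$ is nondecreasing, $\zeta':=\mu\,(W'(p),(1-\kappa)\chi_*^{-2})$ belongs to $\mathcal K$. By \eqref{e.derivative}, minimality in the direction $\zeta'-\zeta$ gives the first inequality in
\[
\ell(\zeta,\nu')-\ell(\zeta,\nu)\ge\ell(\zeta',\nu')-\ell(\zeta',\nu)\ge\mu\big(S_\kappa(\nu)-S_\kappa(\nu')\big).
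\]
The second inequality follows from \eqref{e.tangent}. Thus $\nu$ attains $\Pi_{\mu,\kappa}(\zeta)$. Since $\int p^2<\pi<1$, stationarity at $\nu$ gives $\zeta=\zeta'$. This includes the coordinates with $p_j=0$, at which optimality forces $q_j=0=W'(0)$.

\step{Step 3: Second-order conditions.}
We show that, for every $j$,
\begin{equation}\label{e.replicon}
\rho_j\le\frac1{\mu\,\omega(y_j)}+\frac3K.
\end{equation}
If $q_j=q_{j+1}$, then $p_j=p_{j+1}$ by Step~2, so $M_j=M_{j+1}$. By \eqref{e.second}, we then have $A_j=\bE[A_{j+1}\mid\cF_j]$, and $\rho_j\le\rho_{j+1}$. We may thus assume that $q_j<q_{j+1}$ or $j=K$. In the latter case, append a level $K+1$ carrying a linear field; since $m_K=1$, this only adds a constant to $X_K$.

Increase $q_j$ by a small $\eta>0$. This moves a Gaussian field $h$ of variance $\eta$ from level $j+1$ to level $j$. Let $\tilde X(x+h)$ be the new function at level $j$, so that $X_j=m_j^{-1}\log\E_he^{m_j\tilde X(x+h)}$. All derivatives in $x_s$ are bounded, and Taylor's formula gives
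\[
\tilde X=X_j-\tfrac\eta2\big(\Delta X_j+m_j|\nabla X_j|^2\big)+O(\eta^2),
\]
together with the corresponding expansions of the derivatives.

The field $h$ is now integrated with the parameter $m_{j-1}$, which produces $X_j-\frac\eta{2K}|M_j|^2+O(\eta^2)$. The logarithmic density of the variables in $\cF_j$ is $m_{j-1}X_j-\frac1K\sum_{i<j}X_i$, so it changes by at most $\eta/K+O(\eta^2)$. Given these variables, the mean of $|\nabla\tilde X(h)|^2$ under the tilt $e^{m_{j-1}\tilde X(h)}$ is
\[
|M_j|^2+\eta\big(|A_j|^2-\tfrac2KM_j\cdot A_jM_j\big)+O(\eta^2).
\]
The new value of $p_j$ is thus at least $p_j+\eta(\rho_j-3/K)+O(\eta^2)$. By \eqref{e.derivative}, the free energy increases by at most
\[
\frac\eta{2K}y_j-\frac{\eta^2}{4K}\Big(\rho_j-\frac3K\Big)+O(\eta^3).
\]
On the other hand, $W''\ge\omega(y_j)$ on $[p_j,1)$. By Step~2 and \eqref{e.tangent}, $\Pi_{\mu,\kappa}$ increases by at least
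\[
\frac1K\min_{x\ge0}\Big\{\frac\eta2(y_j-x)+\frac{\mu\,\omega(y_j)}4x^2\Big\}=\frac\eta{2K}y_j-\frac{\eta^2}{4K\mu\,\omega(y_j)}.
\]
By minimality, the first increase is at least the second. This proves \eqref{e.replicon}.

\step{Step 4: The differential inequality.}
Suppose that $T$ is differentiable at $t\in(0,t_1)$. We use the same $(\zeta_s)$ as a competitor at slightly earlier times. Since $\Pi$ is nonincreasing in $\kappa$, we may keep $\kappa$ frozen, and we obtain
\begin{equation}\label{e.Tprime}
T'(t)\ge\frac12\int_0^1\bE_u\big[\zeta^\circ(\one,u)-\zeta^\circ(R,u)\big]\d u+\sum_sn_sS_\kappa(\nu_s).
\end{equation}
We claim that $T'(t)\ge\cP-C\kappa^2\mathcal B$. All terms in \eqref{e.Tprime} are nonnegative, so we may assume that $S_\kappa(\nu_s)\le\cP$ for every $s$. By \eqref{e.Sbounds}, both $\chi_*$ and $y(1-\Lambda^{-1})$ are then bounded below in terms of $\cP$ and $n$ only. Since $\omega(y)\le(y\chi_*)^{-2}$, the bound \eqref{e.replicon} implies \eqref{e.hyp} once $K$ is large, uniformly in $t$. With $\eps=C_1\kappa^2$, Proposition~\ref{p.entropy} gives
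\[
\sum_sn_sS_\kappa(\nu_s)\ge(1-6\eps)\sum_sn_sS(p_s^\sharp)-2\eps N.
\]
The expectation of a product of nonnegative random variables with given laws is largest for the monotone coupling. Applying this to each term of $\zeta^\circ$ gives $\int\bE_u\zeta^\circ(R,u)\d u\le\int\zeta^\circ(\tilde p(u),u)\d u$. Moreover,
\[
\int\big(\xi(\one)-\xi(\tilde p)\big)\ge(1-\eps)\int\big(\xi(\one)-\xi(p^\sharp)\big),\qquad\int|\tilde p_s-p_s^\sharp|\le\eps.
\]
Since $p^\sharp$ is a competitor in \eqref{e.P}, the claim follows.

\step{Step 5: Conclusion.}
The function $T$ is nondecreasing, and $\int_0^{t_1}\kappa^2\d t\le\eps_n\int_0^1\lambda^{-2/3}\d\lambda=3\eps_n$. Therefore
\[
F(\zeta^\circ)\ge T(t_1)\ge T(0)+\int_0^{t_1}T'\ge-\eps_0N+t_1\cP-C\eps_n\mathcal B\ge\cP-C\eps_n\mathcal B.
\]
Together with Proposition~\ref{p.upper}, this proves \eqref{e.main}.\qed

\section{Consequences and optimality}\label{s.cor}

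\begin{proof}[Proof of Corollary~\ref{c.main}]
\emph{Part (1).} By rotation invariance, $F(\xi,q,h)=f((|h_s|)_s)$ for a convex function $f$ that is even in each variable. Thus $\partial_sf\ge0$ on $\R_+^\sS$. Let $g_s$ be independent standard Gaussian vectors in $\R^{n_s}$, and set $x_s:=\sqrt{c_s}\,|g_s|$. The function
\[
\bar f(c):=F(\xi+c\cdot r,q)=\E f(x)
\]
is concave by Lemma~\ref{l.concave}. Since $\E|g_s|\ge\sqrt{n_s-1}$, Jensen's inequality gives $F(\xi,q,h)\le\bar f(c)$ for $c_s=|h_s|^2/(n_s-1)$.

Now take $c_s=|h_s|^2/(n_s+2)$, ignoring the species with $h_s=0$. The operator $2c_s\partial_{c_s}$ maps $\E\varphi(x)$ to $\E[x_s\partial_s\varphi(x)]$, which also equals $\E[(|g_s|^2-n_s)\varphi(x)]$. We combine this with the inequality $x-\theta\le x(x^2-\theta^2)/(2\theta^2)$, valid for $x\ge0$ and $\theta>0$, and get
\[
\E\big[\partial_sf(x)(x_s-|h_s|)\big]\le\frac{\E\big[x_s\partial_sf(x)(|g_s|^2-n_s-2)\big]}{2(n_s+2)}=\frac{2c_s^2\,\partial^2_{c_s}\bar f}{n_s+2}\le0.
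\]
By convexity of $f$, it follows that $F(\xi,q,h)\ge\bar f(c)$.

We apply \eqref{e.main} to both choices of $c$. Each is $1+O(1/n)$ times $|h_s|^2/n_s$ in every coordinate. As all terms in \eqref{e.P} are nonnegative, both values of $\cP$ are $(1+O(1/n))\,\cP(\xi_h,q)$.

\step{Part (2).} Apply \eqref{e.main} to $\beta^2\xi$ with $q=0$, divide by $\beta$, and let $\beta\to\infty$.

\step{Part (3).} Call a species small if $n_s<n':=\bar n^{3/5}(\log2\bar n)^{2/5}$. Let $\xi'$ be obtained from $\xi$ by setting $r_s=1$ for the small species. Jensen's inequality in the spins of these species gives $F(\xi,0)\ge F(\xi',0)$. Choosing $p_s=0$ for them gives $\cP(\xi,0)\le\cP(\xi',0)+Bn'|\sS|$. Also $\cP(\xi',0)\le BN$. It remains to apply \eqref{e.main} to $\xi'$, if any species is left.
\end{proof}

\begin{proof}[Optimality of the exponent in Theorem~\ref{t.main}]
Take one species and $\xi(r)=r^2$, so that $\max H=\lambda_1/\sqrt2$. For every $z_0>0$,
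\[
\cP(\beta^2\xi,0)=\inf_p\int_0^1\Big(\beta^2\chi_p+\frac n{2\chi_p}-\frac n{2z}\Big)\d z\ge\int_{z_0}^1\Big(\beta\sqrt{2n}-\frac n{2z}\Big)\d z.
\]
Hence $\mathcal G\ge\sqrt{2n}$. The variable $n^{1/6}(\lambda_1-2\sqrt n)$ converges in law to the GOE Tracy--Widom distribution, whose mean is negative \cite{TW}. Its upper tail decays exponentially, uniformly in $n$ \cite{LR}. Thus $\E\max H\le(1-cn^{-2/3})\,\mathcal G$ for some $c>0$ and all large $n$. If \eqref{e.main} held with $o(n^{-2/3})$ in place of $\eps_n$, so would part (2) of the corollary, which is a contradiction.
\end{proof}

\end{document}
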